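# Exact Recovery from Radial Lines: $\log^3 N$ Well-Chosen Angles, or $\sqrt N$ Equal Ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** Compressed sensing began with an experiment in which total-variation minimization reproduced the Shepp–Logan phantom exactly from Fourier samples on 22 radial lines. This paper analyzes that experiment in its original form, with the isotropic discrete total variation and with lines rounded to the frequency grid.

Let $f$ be an $N\times N$ image of a fixed superposition of ellipses, or of other smooth convex shapes with positive curvature. We show that $O(\log^3N)$ lines, drawn from an explicit distribution independent of the image, recover $f$ exactly with high probability. The number of samples is then within a factor $\log^3N$ of the number of edge pixels.

Equally spaced lines behave differently. For analytic edges, $C\sqrt N$ of them recover $f$, with no randomness and no logarithmic loss. Fewer than $c\sqrt N$ fail for every phantom, unless the diagonals are among the lines.

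## 1 Introduction

### 1.1 The phantom experiment

Put $e(t)=e^{2\pi it}$. For an image $g$ on $\mathbb Z_N^2$ let
$$\hat g(k)=\sum_xg(x)e(-k\cdot x/N),\qquad \nabla g(x)=\big(g(x)-g(x-e_1),\ g(x)-g(x-e_2)\big),$$
and $\|g\|_{BV}=\sum_x|\nabla g(x)|$, where $|\cdot|$ is the Euclidean norm. Frequencies are the $k\in\mathbb Z^2$ with $|k|_\infty\le N/2$. Candès, Romberg and Tao [1] solved
$$\min\|g\|_{BV}\quad\text{subject to}\quad \hat g|_\Omega=\hat f|_\Omega \tag{1.1}$$
with $f$ the $512\times512$ Shepp–Logan phantom and $\Omega$ a star of 22 lines. The minimizer was $f$.

They then proved that, up to a logarithm, one random frequency per nonzero entry recovers a sparse signal. That theorem needs independently chosen frequencies and does not apply to a star. Two questions remain. How many lines does the experiment need? Can radial lines reach the sample size of the random theory?

### 1.2 Main results

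A *phantom* is a finite, nonempty sum $F=\sum_i a_i1_{E_i}$ with real $a_i\ne0$. The $E_i\subset(0,1)^2$ are compact convex sets whose boundaries are smooth, have positive curvature, and meet one another only transversally. The phantom is *analytic* if the boundaries are real-analytic. The Shepp–Logan phantom is an example. We set $f(x)=F(x/N)$ and $T=\{x:\nabla f(x)\ne0\}$, so that $|T|\asymp N$.

Write $u=u(\theta)=(\cos\theta,\sin\theta)$. A *star* with angles $\theta_1,\dots,\theta_L$ is a set $\Omega$ of frequencies with two properties:

- it contains every $k$ with $|k|_\infty<N/2$ within distance $1/4$ of some line $\mathbb Ru(\theta_j)$;
- each of its points is within distance $1/2$ of one of these lines.

Rounding each line to the grid in the usual way gives a star. We say that (1.1) *recovers* $f$ if $f$ is its only minimizer. Throughout, $N$ is large in terms of $F$.

Define a probability density on $[0,\pi)$ by
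$$\nu(\theta)=\frac1{2\pi}+\frac1{\mathcal Z}\sum_{m\in\mathbb Z^2\setminus\{0\}}\frac{|m|^{-3}}{|m\cdot u^\perp|+N^{-1/2}},\tag{1.2}$$
where $\mathcal Z\asymp\log N$ is the normalizing constant. It crowds lines near the directions of short lattice vectors.

**Theorem 1.1.** *Let $F$ be a phantom and $M>0$. Draw $L\ge C(F,M)\log^3N$ angles independently from $\nu$. Then (1.1) recovers $f$ with probability at least $1-N^{-M}$.*

Thus $O(|T|\log^3N)$ samples on radial lines suffice. The next two theorems concern the angles used in the experiment.

**Theorem 1.2.** *Let $F$ be an analytic phantom and $\theta_j=\theta_0+\pi j/L$, with $\theta_0$ arbitrary. If $L\ge C(F)\sqrt N$, then (1.1) recovers $f$.*

**Theorem 1.3.** *(a) Let $F$ be any phantom. If every line makes an angle of at least $C(F)/\sqrt N$ with both diagonals, then $f$ is not a minimizer of (1.1). In particular, recovery fails for $\theta_j=\pi j/L$ when $4\nmid L$ and $L\le c(F)\sqrt N$.*

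*(b) There is a phantom of four discs for which, when $4\mid N$, recovery fails for $\theta_j=\pi j/L$ and every $L\le c\sqrt N$.*

Equal angles therefore need of order $N^{3/2}$ samples, far more than the sparsity predicts. By (a), $o(\sqrt N)$ uniformly random angles also fail with probability tending to one. So some concentration of angles, as in (1.2), is necessary.

It is pleasant that $22\approx\sqrt{512}$. Our constants are not explicit, however, and the theorems do not certify that particular instance.

### 1.3 Connections with existing work

Guarantees for total-variation minimization are known for random matrices [2] and for independently chosen frequencies [3, 4]. Holler and Wirth [5] treat axis-parallel edges with the anisotropic functional. Boyer, Bigot and Weiss [6] give support-dependent bounds for random blocks of samples, and Dossal, Duval and Poon [7] recover point sources from radial lines.

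For the Radon transform, Alberti, Felisi, Santacesaria and Trapasso [8] prove that a number of angles proportional to the wavelet sparsity suffices, up to logarithms. For a phantom that number is at least of order $N$. Empirical and average-case studies of few-view tomography include [9, 10]. We know of no published theorem showing that (1.1) recovers curved edges from $o(N)$ lines.

Several ideas below have precedents:

- Inexact dual certificates come from [11, 12], and Sobolev-type inequalities entered the subject in [2].
- The special role of rays tangent to an edge is familiar from microlocal tomography [13].
- Lemma 3.1 is in the tradition of the band-limited concentration problems of [14].
- The discrete isotropic total variation is known to blur some oblique edges [15].
- Section 4 uses van der Corput's method for lattice points near curves [16].

## 2 Strategy

We write $\operatorname{sgn}z=z/|z|$ and $\operatorname{sgn}0=0$. For a symbol $G$ on $[-\frac12,\frac12]^2$, the operator $G(D)$ multiplies $\hat g(k)$ by $G(k/N)$. On $\mathbb R^d$, $\hat g$ and $\check g$ are the Fourier transform and its inverse. Implied constants may depend on $F$ and on parameters fixed earlier. Fix an even smooth function $0\le b\le1$, supported in $(-\frac12,\frac12)$ and equal to 1 on $[-\frac14,\frac14]$.

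### 2.1 Duality

The edge set is thin enough for a trace inequality to hold. The proof is in the Appendix.

**Lemma 2.1.** *There is a set $X$ of $O(1)$ pixels such that every image $h$ obeys*
$$\|\nabla h\|_{\ell_1(T\setminus X)}\lesssim\|\nabla h\|_{\ell_1(T^c)}+N^{-1}\|h\|_1 .$$

Because of this, a certificate need only be approximately correct.

**Lemma 2.2.** *Given $F$ and $c_0\in(0,1]$, there are $\varepsilon_0,k_0>0$ with the following property. Suppose that*

1. *$\Omega$ contains every $k$ with $|k|\le k_0$;*
2. *some kernel $\mathcal K$ with spectrum in $\Omega$ has $\|\mathcal K-\delta_0\|_\infty\le\varepsilon_0$;*
3. *some vector field $P$ with spectrum in $\Omega$ has $\|P-Z\|_\infty\le\varepsilon_0$, where $Z=\operatorname{sgn}\nabla f$ on $T$ and $|Z|\le1-c_0$ off $T$.*

*Then*
$$\|f+h\|_{BV}\ge\|f\|_{BV}+\varepsilon_0\|h\|_{BV}\quad\text{whenever }\hat h|_\Omega=0.\tag{2.1}$$
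*In particular, (1.1) recovers $f$.*

**Proof.** By (1), $h$ is annihilated by a smooth averaging kernel of width $N/k_0$, so $\|h\|_1\lesssim(N/k_0)\|\nabla h\|_1$. By (2), $\nabla h=(\delta_0-\mathcal K)*\nabla h$, so $\|\nabla h\|_{\ell_1(X)}\le|X|\varepsilon_0\|\nabla h\|_1$. For large $k_0$ and small $\varepsilon_0$, Lemma 2.1 now gives $\|\nabla h\|_1\le C_0\|\nabla h\|_{\ell_1(T^c)}$ with $C_0=C_0(F)$. Since $\langle P,\nabla h\rangle=0$,
$$\|f+h\|_{BV}-\|f\|_{BV}\ge\operatorname{Re}\langle Z-P,\nabla h\rangle+c_0\|\nabla h\|_{\ell_1(T^c)}\ge(c_0/C_0-\varepsilon_0)\|h\|_{BV}.$$
Take $\varepsilon_0\le c_0/2C_0$. Uniqueness follows because $\hat h(0)=0$. ∎

### 2.2 Backprojection along one line

For small $\varepsilon$, let $\chi_1$ be the 1-periodic function equal to $1-b((t-\frac12)/\varepsilon)$ on $[0,1]$. Put
$$\chi(\xi)=\chi_1(\xi_1)\chi_1(\xi_2)-b(|\xi|/\varepsilon)$$
on $[-\frac12,\frac12]^2$, and $\chi=0$ elsewhere. This symbol is smooth and even, $0\le\chi\le1$, and it vanishes near the origin and near the boundary of the square.

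Fix an even $\psi\in C_c^\infty(-\frac14,\frac14)$ with integral 1, and define $K_\theta$ by
$$\hat K_\theta(k)=|k\cdot u|\;\chi\big((k\cdot u)u/N\big)\,\psi(k\cdot u^\perp).$$
Its spectrum lies in any star having $\theta$ as an angle. By Poisson summation, $K_\theta$ is the $N\mathbb Z^2$-periodization of
$$J_\theta(z)=\varphi_\theta(z\cdot u)\,\check\psi(z\cdot u^\perp/N),\qquad\hat\varphi_\theta(\lambda)=|\lambda|\chi(\lambda u).$$
The even functions $\varphi_\theta$ and their $\theta$-derivatives are uniformly Schwartz. Hence
$$|J_\theta(z)|\lesssim(1+|z\cdot u|)^{-10}(1+|z|/N)^{-10}.\tag{2.2}$$

If $G$ is even, smooth and constant near the origin, then for $k\ne0$
$$\int_0^\pi|k\cdot u|\,G\big((k\cdot u)u/N\big)\psi(k\cdot u^\perp)\,d\theta=G(k/N)+O(N^{-2}\|G\|_{C^2}).\tag{2.3}$$
To see this, substitute $t=k\cdot u^\perp$, expand $(k\cdot u)u=k-tk^\perp/|k|+O(1/|k|)$, and use $\int t\psi(t)\,dt=0$.

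### 2.3 The field along one edge

Let $\gamma=\partial(NE)$, where $E$ is one of the $E_i$. Parametrize it counterclockwise by arclength as $p(s)$, with tangent $\tau$, inward normal $n$ and curvature $\kappa\asymp1/N$. For $y$ near $\gamma$, let $s(y)$ be the parameter of the nearest point and $t(y)$ the signed distance, positive inside.

The field $Z_\gamma=\operatorname{sgn}\nabla1_{NE}$ is supported where $|t|\le1$. For a straight edge it would be
$$Z_n(t)=\operatorname{sgn}\big(1_{t\ge0}-1_{t\ge n_1},\ 1_{t\ge0}-1_{t\ge n_2}\big).$$
The support $T_n$ of $Z_n$ is the interval spanned by $0,n_1,n_2$.

Let $\Psi(n,t)$ and $v(n)$ be smooth and $\mathbb R^2$-valued, with $|\Psi|\le1$ and $\Psi(n,t)=v(n)$ for $|t|\ge A$, where $A\ge2$. Define the *edge field* and its *profile* by
$$Y(y)=\begin{cases}Z_\gamma(y)-v(n),&Z_\gamma(y)\ne0,\\ \Psi(n,t)-v(n),&\text{otherwise,}\end{cases}\qquad 
\Phi_n(t)=\begin{cases}Z_n(t)-v(n),&t\in T_n,\\ \Psi(n,t)-v(n),&\text{otherwise.}\end{cases}$$
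In $Y$, the quantities $n$ and $t$ are evaluated at $y$, and $Y=0$ at distance $A$ or more from $\gamma$.

Let $\Phi_n^\delta$ be the convolution of $\Phi_n$ with a standard mollifier supported in $[-\delta,\delta]$. Let $\Theta_n^\delta$ be the same mollification of
$$\delta\,1_{[-A-3,A+3]}+1_{\{\operatorname{dist}(t,\{0,n_1,n_2\})\le3\delta\}}.$$
Both Fourier transforms are Lipschitz in $(n,\lambda)$, uniformly in $\delta$, and
$$|\hat\Phi_n^\delta(\lambda)|+|\hat\Theta_n^\delta(\lambda)|\lesssim\min(1,(\delta|\lambda|)^{-3}),\qquad|\hat\Theta_n^\delta|\lesssim\delta.\tag{2.4}$$

**Lemma 2.3.** *(a) For large $N$, $\|Y-\chi(D)Y\|_\infty+\|\delta_0-\chi(D)\delta_0\|_\infty\lesssim\varepsilon$, with a constant independent of $\varepsilon$.*

*(b) Let $p\in\gamma$ have normal $n$. If $(1+|y-p|)^2\le c\delta N$ and $t=n\cdot(y-p)$, then $|Y(y)-\Phi_n^\delta(t)|\lesssim\Theta_n^\delta(t)$.*

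**Proof.** (a) The bound for $\delta_0$ holds because $\chi=1$ outside a set of area $O(\varepsilon)$. Next write
$$1-\chi=(1-\chi_1(\xi_1))+\chi_1(\xi_1)(1-\chi_1(\xi_2))+b(|\xi|/\varepsilon).$$
The kernel of $1-\chi_1$ is $\varepsilon(-1)^y\check b(\varepsilon y)$. It has bounded $\ell_1$ norm, and its partial sums are $O(\varepsilon)$. By convexity, $Y$ has variation $O(1)$ along each row and column. Summation by parts therefore handles the first two terms. The third has kernel $O(\varepsilon^2(1+\varepsilon|z|)^{-3})$, and $Y$ has $O(r)$ points in a ball of radius $r\ge1$.

(b) The signed distances of $y$ and $y-e_i$ differ from $t$ and $t-n_i$ by at most $\delta$, and the normal changes by $O(\delta)$. So $Y(y)=\Phi_n^\delta(t)+O(\delta)$ unless $t$ is within $2\delta$ of $0$, $n_1$ or $n_2$. Both sides vanish for $|t|>A+1$. ∎

We also fix a majorant $H(t)\asymp(1+|t|)^{-4}$ whose Fourier transform is Lipschitz and supported in $[-\frac12,\frac12]$. One is obtained by convolving $(1+|t|)^{-4}$ with a nonnegative band-limited Schwartz function.

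### 2.4 Architecture of the argument

Both certificates are sums of backprojections. The difficulty is that a ray tangent to an edge meets $\sqrt N$ edge pixels, while a transversal ray meets $O(1)$.

In Section 3 we choose $Z$ off $T$ so that nearly tangent rays carry almost no information, and we discard those rays. This is impossible near a few lattice directions, and there the density (1.2) supplies extra lines.

In Section 4 there are enough lines to absorb the tangent rays. The transversal rays then contribute $O(1)$ in absolute value. Without randomness, their cancellation has to come from the arithmetic of the grid.

## 3 Construction of the Dual Field

### 3.1 A profile without low frequencies

The point $\lambda n$ lies in the frequency square when $|\lambda|\le\lambda_n:=1/(2|n|_\infty)$.

**Lemma 3.1.** *There is an absolute $c_0>0$ such that, for every $\varepsilon_1>0$, one can choose $\Psi,v,A$ with $|\Psi|\le1-c_0$ and*
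$$|\hat\Phi_n(\lambda)|\le\varepsilon_1\quad\text{for all }n\text{ and all }|\lambda|\le\lambda_n.$$

**Proof.** The interval $T_n$ has length at most $1/\lambda_n$. Let $Z_n^{\rm per}$ be the $1/\lambda_n$-periodization of $Z_n$, so that $|Z_n^{\rm per}|\in\{0,1\}$. Each component of $Z_n^{\rm per}$ vanishes on at least half of every period. It is not a constant unit vector, so its mean $v_n$ has $|v_n|<1$. By continuity, $\sup_n|v_n|<1$.

We claim that for some $c_0>0$, all $n$, and all $g\in L^1(\mathbb R;\mathbb R^2)$ with spectrum in $|\lambda|\le\lambda_n+c_0$,
$$\int_{T_n}Z_n\cdot g-v_n\cdot\int g\le(1-c_0)\int_{T_n^c}|g|.\tag{3.1}$$
Otherwise there are counterexamples $g_j$ with $\|g_j\|_1=1$, whose normals converge to some $n$ and whose constants $c_0$ tend to 0. By Bernstein's inequality, a subsequence converges locally uniformly to a function $g$ with spectrum in $|\lambda|\le\lambda_n$. Put $\mu=1-\|g\|_1=\lim\|g_j-g\|_1$. In the limit,
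$$\int_{T_n}Z_n\cdot g-v_n\cdot\int g+|v_n|\mu\ge\int_{T_n^c}|g|+\mu .$$
The continuous function $\hat g$ vanishes at the nonzero multiples of $\lambda_n$, so $\int Z_n^{\rm per}\cdot g=v_n\cdot\int g$. Hence
$$-\int_{T_n^c}Z_n^{\rm per}\cdot g\ge\int_{T_n^c}|g|+(1-|v_n|)\mu.$$
This forces $\mu=0$ and $g=-|g|Z_n^{\rm per}$ off $T_n$. Each component of the analytic function $g$ then vanishes on an interval. So $g=0$, contradicting $\mu=0$.

Decrease $c_0$ so that $|v_n|\le1-c_0$ for all $n$. By (3.1) and the Hahn–Banach theorem, $Z_n|_{T_n}$ extends to a function $Z^*$ on $\mathbb R$ such that $|Z^*|\le1-c_0$ off $T_n$ and $Z^*-v_n$ annihilates all such $g$.

Multiply $Z^*-v_n$ by $G(t/A')$, where $G$ is a band-limited Schwartz function with $0\le G\le1=G(0)$, and $A'$ is large. The product is integrable, and its Fourier transform vanishes on $|\lambda|\le\lambda_n$. After adding $v_n$ back, it is still bounded by $1-c_0$ off $T_n$, and it is arbitrarily close to $Z_n$ on $T_n$.

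Now cut off the tails, mollify, and restore the values $Z_n$ on $T_n$. These changes are arbitrarily small in $L^1$. We obtain a pair $(\Psi,v)$ that works at $n$ with $\varepsilon_1/2$, and hence at all nearby normals with $\varepsilon_1$. The requirements are convex in $(\Psi,v)$, so a partition of unity on the circle finishes the proof. ∎

### 3.2 The target field

Let $Y_i$ be the edge field of $\gamma_i=\partial(NE_i)$ for this profile, multiplied by $\operatorname{sgn}a_i$. Let $\varrho(y)$ be a regularized distance to the crossing points of the curves, capped at $N$. It is comparable to the capped distance and obeys $|\nabla^l\varrho|\lesssim\varrho^{1-l}$. By transversality, the sets $\{|t_i|<c\varrho\}$ are disjoint for small $c$.

Let $0\le\zeta\le1$ be smooth, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. For a large constant $\varrho_0$ put
$$\Pi=\zeta(\varrho/\varrho_0)\sum_i\operatorname{sgn}(a_i)\,v(n_i)\,b\big(t_i/(c\varrho)\big).$$
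Then $|\Pi|\le1-c_0$ and $|\nabla^l\Pi|\lesssim\max(\varrho,\varrho_0)^{-l}$.

Where $\varrho\ge2\varrho_0$, the field $\Pi+\sum Y_i$ equals $\operatorname{sgn}\nabla f$ on $T$ and has modulus at most $1-c_0$ off $T$. So there is a bounded field $Z'$, supported on $O(\varrho_0^2)$ pixels, such that
$$Z=\Pi+\sum_iY_i+Z'$$
is admissible in Lemma 2.2.

### 3.3 Discarding the tangent rays

Let $\delta$ be small, $Q=\delta^{-4}$, and $\Lambda$ large. For a unit vector $\tau$ set
$$\alpha(\tau)=\min\{|m\cdot\tau|:m\in\mathbb Z^2,\ 0<|m|\le Q\}.$$
This function is at most 1 and is $Q$-Lipschitz. For one edge, with $\tau=\tau(s(y))$ and $\alpha=\alpha(\tau)$, define
$$w_\theta(y)=\zeta(\alpha\sqrt N/\Lambda)\,b(u\cdot\tau/\alpha).$$
We shall withhold $w_\theta Y$ from the line with angle $\theta$. The next lemma says that little is lost.

**Lemma 3.2.** *If $\Lambda$ is large in terms of $\delta$, then $\mathcal D=\int_0^\pi K_\theta*(w_\theta Y)\,d\theta$ obeys $\|\mathcal D\|_\infty\le2\varepsilon_1+O(\delta)$ for large $N$. The implied constant is independent of $\delta$.*

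**Proof.** Let $\zeta_s=\zeta(\alpha\sqrt N/\Lambda)$, $\tilde\alpha=\max(\alpha,\Lambda/\sqrt N)$, and
$$G_s(\xi)=\chi(\xi)\,b\big(\xi\cdot\tau/(\tilde\alpha|\xi|)\big).$$
This symbol has $C^2$ norm $O(\tilde\alpha^{-2})$ and support of area $O(\tilde\alpha)$. So (2.3) identifies the kernel acting on each of the $O(N)$ pixels $y$, up to a uniform error $O(N^{-3/2})$. Extending $Y$ periodically, we get
$$\mathcal D(x)=\sum_{y\in\mathbb Z^2}\zeta_{s(y)}Y(y)\,\check G_{s(y)}(x-y)+O(N^{-1/2}).$$
Integration by parts gives
$$|\check G_s(z)|\lesssim\tilde\alpha\,(1+|z\cdot n|+\tilde\alpha|z\cdot\tau|)^{-10}.$$
The $s$-derivative of $\check G_s$ obeys the same bound multiplied by $Q/(N\tilde\alpha)$.

Let $p=p(s_0)$ be the point of the periodized curve nearest to $x$. From now on $n,\tau,\alpha_0$ are the values of $n,\tau,\tilde\alpha$ at $p$. Put $D_0=1/(\delta\alpha_0)$, and note that $|y-p|\le2|y-x|+A$ on the support of $Y$.

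For $D_0<|y-p|\le c\alpha_0N/Q$ we have $\tilde\alpha\asymp\alpha_0$, and these terms sum to $O(\delta^9)$. For more distant $y$ we use $\tilde\alpha\ge\Lambda/\sqrt N$, and get $O((Q/\Lambda^2)^9)$.

For $|y-p|\le D_0$, replacing $s(y)$ by $s_0$ costs $O(Q/(\delta\Lambda^2))$ in total. Lemma 2.3(b) applies to these $y$, since $D_0^2\le N/(\delta\Lambda)^2$. The function $\mathcal H(z)=\alpha_0H(n\cdot z)H(\alpha_0\tau\cdot z)$ dominates $\check G_{s_0}$. Extending the sums to all of $\mathbb Z^2$ costs $O(\delta)$, and so
$$|\mathcal D(x)|\le\zeta_{s_0}\Big|\sum_y\Phi_n^\delta(n\cdot(y-p))\check G_{s_0}(x-y)\Big|+C\zeta_{s_0}\sum_y\Theta_n^\delta(n\cdot(y-p))\mathcal H(x-y)+O(\delta).$$

We may assume $\zeta_{s_0}\ne0$, so that $\alpha_0=\alpha(\tau)$. Apply Poisson summation to both sums. In the first, the term indexed by $m\in\mathbb Z^2$ is at most
$$\int|\hat\Phi_n^\delta(\lambda)|\,|G_{s_0}(m-\lambda n)|\,d\lambda,$$
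and similarly in the second. Both $G_{s_0}$ and $\hat{\mathcal H}$ are bounded and supported in $\{|\xi|\le1,\ |\xi\cdot\tau|\le\alpha_0/2\}$. There are three cases.

- The terms with $0<|m|\le Q$ vanish, by the definition of $\alpha$.
- The terms with $|m|>Q$ sum to $O(\delta^{-3}/Q)=O(\delta)$, by (2.4).
- The term $m=0$ is at most $2\varepsilon_1$ in the first sum, by Lemma 3.1, and is $O(\delta)$ in the second. ∎

### 3.4 Proof of Theorem 1.1

Define $K_\theta^\flat$ like $K_\theta$, with $b(|\xi|)$ in place of $\chi(\xi)$. Put
$$P_\theta=K_\theta^\flat*\Pi+K_\theta*Z'+\sum_iK_\theta*\big((1-w_\theta^i)Y_i\big),\qquad P=\operatorname{mean}(\Pi)+\frac1L\sum_{j=1}^L\frac{P_{\theta_j}}{\nu(\theta_j)}.$$
The spectrum of $P$ lies in $\Omega$.

*The mean.* By (2.3) and Parseval's formula,
$$\mathbb EP=b(|D|)\Pi+\chi(D)\Big(Z'+\sum_iY_i\Big)-\sum_i\mathcal D_i+o(1)$$
uniformly. Also $\|b(|D|)\Pi-\Pi\|_\infty\lesssim\|\nabla\Pi\|_\infty\lesssim1/\varrho_0$. Choose $\varepsilon_1,\varrho_0,\varepsilon,\delta,\Lambda$ in this order. Lemmas 2.3(a) and 3.2 then give $\|\mathbb EP-Z\|_\infty\le\varepsilon_0/2$.

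*The size of one term.* We claim that $\|P_\theta\|_\infty/\nu(\theta)\lesssim\log N$. Recall that $\nu\ge1/2\pi$. The term with $Z'$ is $O(1)$.

Split $\Pi$ smoothly into $O(\log N)$ pieces, on which $\varrho\asymp\ell$ with $\ell$ dyadic. Each piece has Fourier transform $O(\ell^2(1+\ell|k|/N)^{-3})$. Summing $N^{-2}|k|$ times this bound along a digital line gives $O(1)$. Hence $\|K_\theta^\flat*\Pi\|_\infty\lesssim\log N$.

For an edge, put $\varpi=\alpha(u^\perp)$. If $w_\theta(y)\ne1$, then either $\alpha(\tau)\le2\Lambda/\sqrt N$ or $|u\cdot\tau|\ge\alpha(\tau)/4$. Since $|\varpi-\alpha(\tau)|\lesssim|u\cdot\tau|$, both cases give
$$\varpi\lesssim|u\cdot\tau|+N^{-1/2}.$$
If $\varpi\ge C/\sqrt N$, such $y$ lie along two arcs on which $p(s)\cdot u$ is monotone with speed $\gtrsim\varpi$. A unit strip perpendicular to $u$ then contains $O(1/\varpi)$ of them. In any case it contains $O(\sqrt N)$, by curvature. So (2.2) and (1.2) give
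$$\|K_\theta*((1-w_\theta)Y)\|_\infty\lesssim(\varpi+N^{-1/2})^{-1}\lesssim\nu(\theta)\log N,$$
which proves the claim.

*Conclusion.* By Hoeffding's inequality and a union bound, $\|P-\mathbb EP\|_\infty\le\varepsilon_0/2$ except with probability $O(N^2\exp(-cL/\log^2N))$. This gives condition (3) of Lemma 2.2.

The same argument gives condition (2) for $\mathcal K=L^{-1}\sum_j K_{\theta_j}/\nu(\theta_j)$, whose terms are bounded and whose mean is $\chi(D)\delta_0+o(1)$. Condition (1) holds once every angular interval of length $1/(4k_0)$ contains some $\theta_j$, and this fails with probability $O(e^{-cL})$. ∎

## 4 Equal Angles and Exponential Sums

Now take $\Psi=v=0$, so that $Y=Z_\gamma$. Let $L\ge\Lambda^2\sqrt N$ and $R=\Lambda\sqrt N$, with a new large constant $\Lambda$. Write $u_j=u(\theta_j)$, and put
$$\mathcal K=\frac\pi L\sum_{j=1}^LK_{\theta_j},\qquad J=\frac\pi L\sum_{j=1}^LJ_{\theta_j}.$$
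Our aim is to show that $\mathcal K*Y-\chi(D)Y$ is uniformly small.

### 4.1 The near field

By (2.2),
$$|J(z)|\lesssim\big(L^{-1}+(1+|z|)^{-1}\big)(1+|z|/N)^{-10}.$$
For $|z|\le L$, replacing $\check\psi$ by 1 changes $J(z)$ by $O(1/N)$. The $\pi$-periodic function $\theta\mapsto\varphi_\theta(z\cdot u)$ has integral $\check\chi(z)$, and its second derivative has $L^1$ norm $O(1+|z|)$. The trapezoidal rule therefore gives
$$J(z)=\check\chi(z)+O\big((1+|z|)L^{-2}+N^{-1}\big),\qquad|z|\le L.\tag{4.1}$$
Using (4.1) for $|z|\le N^{1/4}$ and the preceding bound elsewhere, we find
$$\|\mathcal K-\chi(D)\delta_0\|_\infty=o(1).\tag{4.2}$$

Summing (4.1) over the $O(R)$ edge pixels within distance $R+1$ of $x$ gives an error $O(\Lambda^{-2})+o(1)$. The more distant pixels contribute $o(1)$ to $\chi(D)Y(x)$. It remains to bound their contribution to $\mathcal K*Y(x)$.

### 4.2 Shells and tubes

Fix $x\in\mathbb R^2$. The periodization will be handled by translating $x$. Let $d=\operatorname{dist}(x,\gamma)$, attained at $s_0$, and put
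$$\rho(s)=|p(s)-x|,\qquad w(s)=(p(s)-x)\wedge\tau(s),\qquad\beta=w/\rho .$$
Let $\vartheta(s)$ be the angle of $(p(s)-x)^\perp$. Then
$$\beta=u(\vartheta)\cdot\tau,\qquad\vartheta'=\beta/\rho,\qquad w'=\kappa\rho\rho'=\kappa\,(p-x)\cdot\tau.$$
After rescaling, the functions $(p-x)\cdot\tau$ lie in a fixed finite-dimensional space of periodic analytic functions. Nonzero members of such a space have a bounded number of zeros. So $\rho$ and $w$ have $O(1)$ intervals of monotonicity.

For $r\in\{R,2R,4R,\dots\}$, the *shell* $S_r=\{r\le\rho<2r\}$ consists of $O(1)$ arcs. We consider only nonempty shells, so $d\le2r$. Put
$$B=d/r+r/N,\qquad\sigma_r=r/B\le N .$$
Within distance $r/2$ of $S_r$ we have $|s-s_0|\lesssim r$ and $w=\pm d+O(r^2/N)$. Hence $|\beta|\lesssim B$ and $|\beta'|\lesssim B/r$ there.

Fix a large $C_1$ and a small $c_1$. Call the shell

- *steep* if $dN\ge C_1r^2$;
- *flat* if $dN\le c_1r^2$ and $r\le c_1N$;
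- *exceptional* otherwise.

Near a steep or flat shell, $|\beta|\asymp B$. Near a flat one, Taylor's formula gives more precisely
$$|\beta|=(1+O(c_1))\,\kappa(s_0)|s-s_0|/2.\tag{4.3}$$
Put $\omega_r=\sqrt N/r$ for steep and flat shells, and $\omega_r=\sqrt N/r+\sqrt N/L$ for exceptional ones.

**Lemma 4.1.** *Let $I$ be an arc within distance $r/4$ of $S_r$, and let $U\ge1$. The number of pairs $(j,y)$ with $Y(y)\ne0$, $s(y)\in I$ and $|(y-x)\cdot u_j|\le U$ is $O(LU(|I|/r+\omega_r))$.*

**Proof.** Let $I'$ be $I$ enlarged by 1. The count is at most a constant times
$$\sum_j\big|\{s\in I':|(p(s)-x)\cdot u_j|\le U+2\}\big|.$$
The $j$th condition confines $\vartheta$ to a window of length $O(U/r)$ about $\theta_j$, modulo $\pi$.

Cut $I'$ into $O(1)$ arcs on which $w$ is monotone and of one sign. On each of them $\vartheta$ is monotone, and $|ds/d\vartheta|\asymp r^2/|w|$ is comparable to a monotone function. Comparison with an integral bounds the sum by $O(LU|I'|/r)$ plus a constant times the largest arclength of one window. That arclength is $O(\sqrt{UN})$ by curvature. It is $O(UN/r)$ when $|\beta|\asymp B$. ∎

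Define
$$\Sigma(I)=\frac\pi L\sum_j\ \sum_{y:\,s(y)\in I}Y(y)J_{\theta_j}(x-y).$$
Lemma 4.1 and (2.2) give, even with absolute values inside the sums,
$$|\Sigma(I)|\lesssim(1+r/N)^{-10}(|I|/r+\omega_r).\tag{4.4}$$
The terms with $|(y-x)\cdot u_j|>U$ contribute at most $1/U$ times this bound.

By (4.4), the shells with $r>WN$, over all translates of $x$, contribute $O(1/W)$. We fix a large $W$, allow constants to depend on it, and assume $r\le WN$. Then $B\lesssim1$, and only $O(1)$ shells are exceptional.

### 4.3 The phase is nondegenerate

Call $m\in\mathbb Z^2\setminus\{0\}$ *active* in $S_r$ if $|m\cdot\tau|\le|\beta|$ somewhere in $S_r$. Put $\mu=m\cdot\tau$ and $\mu_0=|\mu(s_0)|+|m|r/N$. For active $m$,
$$r/N\le\mu_0\lesssim|m|B.\tag{4.5}$$
Where $w\ne0$ we can use $\vartheta$ as a variable, and
$$\frac{d^2(m\cdot p)}{d\vartheta^2}=\frac{\rho^2V}{w^3},\qquad V=(\mu\rho^2)'w-\mu\rho^2w'.\tag{4.6}$$

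**Lemma 4.2.** *There is an integer $q=q(F,W)$ with the following properties, for all $0<\eta<1$ and all $s$ within distance $r/2$ of $S_r$.*

*(a) $|w|\gtrsim\eta^qBr$, unless $s$ is within $\eta r$ of one of at most $q$ points.*

*(b) For active $m$, we have $|V|\lesssim\mu_0r^2B$. Moreover $|V|\gtrsim\eta^q\mu_0r^2B$, unless $s$ is within $\eta r$ of one of at most $q$ points, which depend on $m$.*

**Proof.** Write $s=s_0+rz$. The functions
$$\tilde\rho=\rho^2/r^2,\qquad\tilde w=w/(Br),\qquad\tilde\mu=\mu/\mu_0$$
are holomorphic and uniformly bounded in a fixed connected complex neighborhood of the relevant interval $|z|\le C$. So is their Wronskian $\tilde V=V/(\mu_0r^2B)$, on a slightly smaller neighborhood.

It suffices to show that no sequence of functions $\tilde w$, or $\tilde V$, tends to zero. Indeed, compactness and Hurwitz's theorem then factor each such function, near the interval, as a monic polynomial of bounded degree times a function bounded away from zero.

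Pass to a subsequence along which all normalized parameters converge.

*Case 1: $r/N$ has a positive limit.* The limits are nonzero multiples of the corresponding functions for the fixed curve $\partial E$, some point $x$ and some unit vector $m$. Not all tangents pass through $x$, so $w\not\equiv0$. If $V\equiv0$, analytic continuation gives $\mu\rho^2=cw$ on the whole curve, with $c\ne0$. At the two zeros of $\mu$ we then have $w=0$. So $x$ lies on two distinct parallel tangents, which is impossible.

*Case 2: $r/N\to0$.* By Taylor's formula the limits have the form
$$\tilde\rho=z^2+d_0^2,\qquad\tilde w=w_0+w_2z^2\not\equiv0,\qquad\tilde\mu=\mu_1+\mu_2z\not\equiv0 .$$
If $\tilde V\equiv0$, then $\tilde\mu\tilde\rho$ is proportional to $\tilde w$. This forces $\mu_2=0$ and $w_2\ne0$.

Now $w_2\ne0$ means that $B\lesssim r/N$ along the sequence. By (4.5), $\mu_0\lesssim|m|r/N$. Thus $m$ is asymptotically parallel to $n(s_0)$, and
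$$\mu_2=\lim\kappa(s_0)\,r\,(m\cdot n(s_0))/\mu_0\ne0.$$
This is a contradiction. ∎

### 4.4 The estimate for one shell

Let $Q_r$ be the length of a shortest active vector, with $Q_r=\infty$ if there is none.

**Lemma 4.3.** *There is a constant $A_0$ such that, for $0<\delta<1$,*
$$|\Sigma(S_r)|\lesssim\delta+\delta^{-A_0}\Big(\omega_r+1_{\{Q_r\le\delta^{-4}\}}\frac{\sqrt{\sigma_r}}L\Big).$$

**Proof.** By (4.4) we may assume that $\delta$ is small and that $\omega_r\le\delta^{A_0}$. Put $Q=\delta^{-4}$.

*Step 1: good arcs.* Remove from $S_r$ the $2\delta^9r$-neighborhoods of the points in Lemma 4.2, for $w$ and for all active $m$ with $|m|\le Q$. There are $O(Q^2)$ such points, so by (4.4) this costs $O(\delta+Q^2\omega_r)$.

Put $\eta=c\delta^{9q}$. Cut the rest of the shell into $O(Q/\eta)$ arcs $I$ of length at most $c\eta r/Q$. Within distance $c\eta r/Q$ of each $I$, we have:

- $|\beta|\ge\eta B$, and $\beta$ is constant up to a factor 2;
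- $|V|\ge\eta\mu_0r^2B$ for each of these $m$.

Call an error *negligible* if it is $O(\delta|I|/r+\delta^{-O(1)}\omega_r)$. Negligible errors sum to an acceptable total.

Near $I$ the angle $\vartheta$ is monotone. Let the *crossings* $s_j$ be the solutions of $\vartheta(s_j)=\theta_j$, where now $j\in\mathbb Z$. There are $O(1+L|I||\beta|/r)$ of them in $I$, so
$$\frac1L\sum_{s_j\in I}|\beta(s_j)|^{-1}\lesssim|I|/r+\omega_r/\eta.\tag{4.7}$$

*Step 2: one crossing at a time.* The terms with $|(y-x)\cdot u_j|>1/\delta$ are negligible. For each remaining term, $s(y)$ is within $D_0=C/(\delta\eta B)$ of the crossing $s_j$, because $|\vartheta'|\gtrsim\eta B/r$.

Since $B\ge r/N$, both $D_0^2/N$ and $D_0/r$ are at most $\delta^{-O(1)}\omega_r^2$. For large $A_0$ they are below any prescribed power of $\delta$. By (4.4), the terms within $D_0$ of an endpoint of $I$ are negligible. So we may sum over the crossings in $I$.

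At a crossing, write $p,n,u,\beta,\rho$ for the values at $s_j$. The parallelogram
$$|n\cdot(y-p)|\le A+4,\qquad|u\cdot(y-p)|\le1/\delta$$
has diameter at most $D_0/2$ if $C$ is large. It contains $O(1/|\beta|)$ lattice points per unit range of $u\cdot y$. By Lemma 2.3(b), the sum over $y$ belonging to this crossing is
$$\check\psi(\rho/N)\sum_{y\in\mathbb Z^2}\Phi_n^\delta(n\cdot(y-p))\,\varphi_{\theta_j}(u\cdot(y-p))+O\Big(\sum_{y\in\mathbb Z^2}\Theta_n^\delta(n\cdot(y-p))\,H(u\cdot(y-p))\Big)+O(\delta/|\beta|).$$
The last error is negligible by (4.7).

*Step 3: Poisson summation.* Write $m=\xi_mn+\lambda_mu$, so that $\lambda_m=m\cdot\tau/\beta$. Each of the two lattice expressions above equals
$$|\beta|^{-1}\sum_{m\in\mathbb Z^2}A_m(s_j)\,e(-m\cdot p(s_j)),$$
where $A_m=\check\psi(\rho/N)\hat\Phi_n^\delta(\xi_m)\hat\varphi_\vartheta(\lambda_m)$ in the first and $A_m=\hat\Theta_n^\delta(\xi_m)\hat H(\lambda_m)$ in the second.

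The coefficient $A_m$ vanishes unless $|\lambda_m|\le1$. So among the nonzero $m$, only active ones occur. The term $m=0$ is zero in the first expression, because $\hat\varphi_\vartheta(0)=0$, and is $O(\delta)$ in the second. By (2.4), the terms with $|m|>Q$ sum to $O(\delta)$. All these contributions are negligible by (4.7). If $Q_r>Q$, the proof is complete.

*Step 4: cancellation.* Fix an active $m$ with $|m|\le Q$, and suppose $A_m\not\equiv0$ on $I$. On $I$, the variation of $m\cdot\tau$ is $O(Q|I|/N)=O(|\beta|)$. Hence $\lambda_m$, $\xi_m$ and $A_m$ have variation $O(1)$. By partial summation, the contribution of $m$ is at most a constant times
$$\frac1{L\eta B}\ \max\Big|\sum_je(m\cdot p(s_j))\Big|,\tag{4.8}$$
where the maximum is over runs of consecutive crossings in $I$. A run has $O(LB)$ terms.

We use van der Corput's second derivative test [16, Theorem 2.2]. It states that if $\lambda\le|g''|\le a\lambda$ on an interval of length $\ell$, then
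$$\Big|\sum_je(g(j))\Big|\lesssim a\ell\lambda^{1/2}+\lambda^{-1/2}+1,$$
the sum being over the integers in the interval.

By (4.6), the second derivative of our phase with respect to $j$ lies in modulus between $c\eta\lambda_*$ and $C\eta^{-3}\lambda_*$, where $\lambda_*=\mu_0r/(BL)^2$. By (4.5),
$$\frac{r^2}{N(BL)^2}\le\lambda_*\lesssim\frac{Q\sigma_r}{L^2}.$$
So (4.8) is at most $\delta^{-O(1)}(\sqrt{\sigma_r}/L+\sqrt N/r)$. Summing over the $\delta^{-O(1)}$ choices of $I$ and $m$ proves the lemma. ∎

### 4.5 Proof of Theorem 1.2

We must sum over $O(\log N)$ shells without losing a logarithm. Put $c=1/(A_0+1)$. Optimizing $\delta$ in Lemma 4.3 gives
$$|\Sigma(S_r)|\lesssim(\omega_r+\sqrt{\sigma_r}/L)^c\lesssim\Lambda^{-c}.$$
This handles the $O(1)$ exceptional shells. Over the steep shells, $\omega_r$ and $\sigma_r\le r^2/d$ are dominated by geometric sequences, so these shells also contribute $O(\Lambda^{-c})$.

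For a flat shell we may also take $\delta=\max(2Q_r^{-1/4},\omega_r^c)$. Hence
$$|\Sigma(S_r)|\lesssim\omega_r^c+\min(\Lambda^{-c},Q_r^{-1/4}).\tag{4.9}$$
We claim that only $O(\log2Q)$ flat shells have $Q_r\le Q$.

Let $m$ be active at $s\in S_r$, and let $\phi\asymp r/N$ be the angle between $n(s_0)$ and $n(s)$. By (4.3), $|m\cdot\tau(s)|\le\frac23\phi$. So $m$ is within an angle $\frac34\phi$ of $\pm n(s)$, and it makes an angle $\asymp r/N$ with $\pm n(s_0)$.

Suppose two flat shells $r'<r$ have $Q_r,Q_{r'}\le Q$, and $r/r'$ exceeds a large constant. Their shortest active vectors then span distinct lines that meet at an angle $O(r/N)$. Such an angle between integer vectors of length at most $Q$ is at least $Q^{-2}$. So $r\gtrsim N/Q^2$, which proves the claim.

By the claim and (4.9), the flat shells contribute $O(\Lambda^{-c}\log\Lambda)$. There are $O(W^2)$ relevant translates of $x$. Choosing first $W$ and then $\Lambda$ large, we make $\|\mathcal K*Y-\chi(D)Y\|_\infty\le\varepsilon$.

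Finally, let $Z=\operatorname{sgn}\nabla f$. It differs from $\sum_i\operatorname{sgn}(a_i)Z_{\gamma_i}$ on $O(1)$ pixels. So Lemma 2.3(a) and (4.2) give
$$\|\mathcal K*Z-Z\|_\infty+\|\mathcal K-\delta_0\|_\infty\lesssim\varepsilon,$$
with a constant independent of $\varepsilon$. The star contains all $k$ with $|k|\le\min(L/2\pi,N/4)$. For small $\varepsilon$, Lemma 2.2 applies with $c_0=1$ and $P=\mathcal K*Z$. ∎

## 5 Failure Below $\sqrt N$ Lines

We prove Theorem 1.3. The directional derivative of the total variation at $f$ is
$$\partial_f(h)=\sum_T\operatorname{sgn}\nabla f\cdot\nabla h+\sum_{T^c}|\nabla h|$$
for real $h$. It is sublinear and at most $\|h\|_{BV}$. We look for $h$ with $\hat h|_\Omega=0$ and $\partial_f(h)<0$.

*A long diagonal run.* Put $j(y)=y_1-y_2$, and let $j_*$ be its minimum on $\gamma_1$. By curvature, there is a point of $\gamma_1$ with $j=\lceil j_*\rceil+\frac12$ at distance $\asymp\sqrt N$ from the minimum point. In a ball of radius $c\sqrt N$ about this point, $\gamma_1$ stays strictly between two consecutive integer levels of $j$. By transversality, no other curve enters the ball. After a translation, and a change of sign if needed,
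$$f=\text{const}+a\,1_{\{j\ge1\}},\qquad a>0,$$
on a ball of radius $c\sqrt N$ about the origin.

*Blurring the run.* Let $G\ge0$ be a Schwartz function with integral 1 and spectrum in $[-1,1]$. Let $G_\ell$ be the $N$-periodization of $G(\cdot/\ell)$, where $\ell=c'\sqrt N$. Define
$$h_0(y)=G_\ell(y_1)\,(1_{\{j=0\}}-1_{\{j=1\}}).$$
In the ball, $\operatorname{sgn}\nabla f$ equals $(1,0)$ on $j=1$ and $(0,-1)$ on $j=0$. Consider one column of the ball, and ignore first differences of $G_\ell$, whose total is $O(1)$.

- The levels $j=0$ and $j=1$ each contribute $-2G_\ell(y_1)$ to $\partial_f(h_0)$.
- The levels $j=-1$ and $j=2$ each contribute $G_\ell(y_1)$.

Any other column contributes at most $7G_\ell(y_1)$. For small $c'$, nearly all the mass of $G_\ell$ lies in the ball, and so $\partial_f(h_0)\le-\ell$.

*Hiding the blur.* The transform $\hat h_0$ is supported where $k_1+k_2$ is within $N/\ell$ of $N\mathbb Z$. This set is a strip about one diagonal, together with small neighborhoods of the two ends of the other.

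Suppose that a line makes an angle of at least $\varpi\ge C/\sqrt N$ with both diagonals. Its frequencies then meet this set only in the disc $|k|\lesssim N/(\ell\varpi)$. For any fixed $\eta>0$ and large $C$, this disc lies in $|k|\le\eta N/4$.

Put $h_1=b(|D|/\eta)h_0$. Then $\hat h_1=\hat h_0$ on all such lines. Also
$$\|h_1\|_{BV}\lesssim\eta\|h_0\|_1\lesssim\eta\ell.$$
For small $\eta$, the image $h=h_0-h_1$ has $\hat h|_\Omega=0$ and $\partial_f(h)\le-\ell/2$. An angle $\pi j/L$ that is not diagonal differs from the diagonal angles by at least $\pi/4L$. This proves (a).

For (b), let $E$ be the disc of radius $1/10$ about $(\frac14,\frac12)$. Let $\mathsf S_\pm$ be the translations by $(\frac14,\pm\frac14)$, and take
$$F=(1-\mathsf S_+)(1-\mathsf S_-)1_E.$$
When $4\mid N$ these translations preserve the grid. Apply the same operator to $h_0-h_1$, constructed for $E$.

The resulting $h$ has $\hat h=0$ on $k_1=\pm k_2$. These are all the frequencies within distance $1/2$ of a diagonal. It also has $\hat h=0$ on the other lines, if $L\le c\sqrt N$. By sublinearity, $\partial_f(h)\le-4\ell+4\|h_1\|_{BV}<0$. ∎

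## 6 Discussion

### 6.1 Stability

Both recovery theorems prove the stronger inequality (2.1). Suppose that the data come from $f+f_1$, where $f_1$ is an arbitrary perturbation, and let $g$ be a minimizer. Then $h=g-f-f_1$ has $\hat h|_\Omega=0$, and $\|f+h\|_{BV}\le\|f\|_{BV}+2\|f_1\|_{BV}$. Therefore
$$\|g-(f+f_1)\|_{BV}\le2\varepsilon_0^{-1}\|f_1\|_{BV},$$
with a constant independent of the resolution.

### 6.2 Open questions

We have not optimized the exponent 3 in Theorem 1.1, and we do not have a deterministic choice of polylogarithmically many angles. When $4\mid L$, Theorem 1.3(b) shows that Theorem 1.2 is sharp over the class of phantoms, but an individual phantom might need fewer lines.

## 7 Appendix: Proof of Lemma 2.1

Let $\Gamma=\bigcup_i\gamma_i$. By transversality, the regions cut out by $\Gamma$ are Lipschitz domains, up to the scaling by $N$. They therefore have the uniform cone property. That is, there are $c>0$ and a finite set of unit vectors such that every $y\notin\Gamma$ has one of them, $v$, with
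$$\operatorname{dist}(y+tv,\Gamma)\ge c\,(\operatorname{dist}(y,\Gamma)+t),\qquad0\le t\le cN.\tag{7.1}$$
Put $A_1=5/c$. Let $X$ consist of the pixels within a large constant distance $C$ of a crossing point, or of a point of $\Gamma$ whose tangent is parallel to $e_1$, $e_2$ or $e_1-e_2$.

Write $\Delta(y)=\{y,y-e_1,y-e_2\}$. If $\Delta(y)$ lies on one side of every curve, then $y\notin T$. Fix $y\in T\setminus X$ and $z\in\Delta(y)$. It suffices to bound the sum of $|h(z)|$ over all such $z$.

*Leaving the edge.* Only one curve passes within $10A_1$ of $z$. Let $n$ be its normal at the nearest point, oriented into the side containing $z$. By curvature and the choice of $X$, each of $|n\cdot e_1|$, $|n\cdot e_2|$ and $|n\cdot(e_1-e_2)|$ is $\gtrsim C/N$.

Among the three triangles containing $z$, take the one in which $z$ is the lowest vertex in the direction $n$. The signed distance to the curve has Hessian $O(1/N)$. So for large $C$ this triangle lies on the same side as $z$.

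Translate the triangle repeatedly by a signed coordinate vector whose inner product with $n$ is at least $1/\sqrt2$. Consecutive translates share a vertex and stay on that side. After $O(1)$ steps we reach a pixel $z'$ with $A_1\le\operatorname{dist}(z',\Gamma)\le A_1+1$. The difference $|h(z)-h(z')|$ is bounded by a constant times $O(1)$ values of $|\nabla h|$ at nearby pixels of $T^c$.

*Moving into the interior.* Choose a lattice path from $z'$, of length $\asymp N$, that stays within distance 2 of the segment in (7.1). It avoids $T$. Averaging along the path gives
$$|h(z')|\lesssim\sum_{\rm path}|\nabla h|+N^{-1}\sum_{\rm path}|h|.$$
If two paths with the same $v$ meet, then one starting point lies within distance 4 of the other segment. By (7.1), the two starting points are then $O(1)$ apart. So each pixel lies on $O(1)$ paths, and summing over $z$ proves the lemma. ∎
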